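\documentclass[leqno,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rL}{\mathrm{L}}
\newcommand{\Ltwo}{\mathrm{L}^2}
\newcommand{\Cstar}{\mathrm{C}^*}
\newcommand{\Cstarred}{\mathrm{C}^*_{\mathrm{red}}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}

\begin{center}
\begin{minipage}{0.9\linewidth}
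\textbf{\LARGE Amenable group von Neumann algebras:\\[0.2em]
groups acting on trees and cocompact amenable subgroups}
\end{minipage}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1em}

\begin{center}
\begin{minipage}{0.8\linewidth}
\textbf{Abstract}.
Let $G$ be a non-amenable closed group of automorphisms of a locally finite tree, acting minimally. We prove that the group von Neumann algebra $\rL(G)$ is amenable if and only if $G$ is 2-transitive on the boundary of the tree. This completes work of Houdayer and Raum. More generally, if a totally disconnected group has a contracting element or is cubulated, then amenability of $\rL(G)$ forces the existence of a cocompact amenable closed subgroup. For groups with rapid decay, we show that $\rL(G)$ is amenable exactly if the hypergroup of double cosets has polynomial growth.
\end{minipage}
\end{center}

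\section{Introduction}

The von Neumann algebra $\rL(G)$ of a discrete group is amenable only if $G$ is amenable. Non-discrete groups behave differently. By Connes' theorem \cite{Co76}, $\rL(G)$ is amenable for every connected Lie group. It is also amenable for every group of type~I, such as $\mathrm{SL}_2(\QQ_p)$ or the automorphism group of a regular tree. So one would like to know which non-amenable totally disconnected groups have an amenable von Neumann algebra.

Houdayer and Raum \cite{HR19} took up this question for non-amenable closed subgroups $G \leq \Aut(T)$ acting minimally on a locally finite tree. They showed that amenability of $\rL(G)$ forces $G$ to be \emph{locally} 2-transitive, which is much weaker than being 2-transitive on $\partial T$. Caprace, Kalantar and Monod \cite[Corollary D]{CKM23} obtained 2-transitivity on $\partial T$ under the stronger hypothesis that $G$ is of type~I, thereby solving the second part of \cite[Problem 1]{HR19}. Recently Houdayer and Morando \cite{HM26} proved the converse: 2-transitivity on $\partial T$ implies type~I. The argument of \cite{CKM23} rests on Glimm's theorem and does not apply to $\rL(G)$. As far as we know, the question for the von Neumann algebra has remained open. We answer it here.

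\begin{thmstar}\label{thm:trees}
Let $T$ be a locally finite tree and $G \leq \Aut(T)$ a non-amenable closed subgroup acting minimally on $T$. Then $\rL(G)$ is amenable if and only if $G$ acts 2-transitively on $\partial T$.
\end{thmstar}

Together with \cite{HM26}, this shows that such a group is of type~I as soon as $\rL(G)$ is amenable. The proof needs only one contracting isometry, in the sense of Section~\ref{sec:contracting}. It assumes neither cocompactness nor unimodularity.

\begin{thmstar}\label{thm:contracting}
Let $G$ be a non-amenable totally disconnected locally compact group acting properly on a geodesic metric space with a contracting element. The following are equivalent.
\begin{enumerate}[label=(\roman*),nosep]
\item $\rL(G)$ is amenable.
\item $\Cstarred(G)$ is nuclear.
\item $\Cstar(G)$ is nuclear.
\item $G$ contains a cocompact amenable closed subgroup.
\item $G$ acts properly and minimally on a locally finite tree, and 2-transitively on its boundary.
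\end{enumerate}
\end{thmstar}

This covers all non-amenable totally disconnected hyperbolic groups. It also covers groups acting properly on a proper CAT(0)-space with a rank one isometry, for instance the complete Kac--Moody groups of irreducible indefinite type over finite fields \cite{CF10}. For hyperbolic groups, \cite[Theorem B]{CKM23} derives (iv) from the type~I property and the existence of a uniform lattice.

Unlike the type~I conjecture of \cite{CKM23}, the implication from (i) to (iv) cannot be expected for all groups. Consider the restricted product of infinitely many copies of $\mathrm{SL}_2(\QQ_p)$ with respect to an Iwahori subgroup. It is an increasing union of open type~I subgroups, so it satisfies (iii). But its boundary $\mathbb{P}^1(\QQ_p)^{\mathbb{N}}$ is not homogeneous, so (iv) fails. We do obtain two results for groups that need not have a contracting element.

\begin{thmstar}\label{thm:cubes}
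Let $G$ be a totally disconnected locally compact group acting properly and cocompactly on a locally finite CAT(0) cube complex. If $\rL(G)$ is amenable, then $G$ contains a cocompact amenable closed subgroup.
\end{thmstar}

\begin{thmstar}\label{thm:rd}
Let $G$ be a compactly generated, unimodular, totally disconnected locally compact group with the rapid decay property, and let $K \leq G$ be a compact open subgroup. The following are equivalent.
\begin{enumerate}[label=(\roman*),nosep]
\item $\rL(G)$ is amenable.
\item $\Cstar(G)$ is nuclear.
\item The hypergroup $K \bs G / K$ has polynomial growth.
\end{enumerate}
These conditions hold if $G$ contains a cocompact amenable closed subgroup.
\end{thmstar}

These results suggest two problems that we could not solve.

\begin{problem}
Decide whether polynomial growth of $K \bs G / K$ implies that a compactly generated group $G$ has a cocompact amenable closed subgroup!
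\end{problem}

\begin{problem}
Extend Theorem~\ref{thm:cubes} to proper cocompact actions on arbitrary proper CAT(0)-spaces!
\end{problem}

We now outline the proof. It follows an idea from Raum's work on $\Cstar$-simplicity \cite{Ra15}. One extends the Plancherel weight to an algebra that also contains functions on a $G$-space, compresses by an averaging projection $p_K$, and confronts the resulting functional with the dynamics of the hypergroup $K \bs G / K$ on the space of $K$-orbits. In \cite{Ra15} the extension comes from the Hahn--Banach theorem and is played against rigidity of the Furstenberg boundary. We use this idea, but no result of that article.

In our setting, amenability of $\rL(G)$ provides an extension that is centralised by the whole Hecke algebra, that is a hypertrace in the sense of \cite{Co76}. It defines a mean on the $K$-orbits, which we play against a paradoxical family of $K$-invariant sets. Elements of the Hecke algebra are not unitary, so the mean need not be invariant. The new points are an inequality that replaces invariance (Proposition~\ref{prop:mean}), and a paradoxical family for which the loss in this inequality is only polynomial (Propositions~\ref{prop:paradox} and~\ref{prop:norm}). The dichotomy behind this family has antecedents in work on quasi-morphisms \cite{BF09,CF10,Ham09}. The norm estimate adapts the proof of Haagerup's inequality \cite{Haa79}.

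\section{Preliminaries}

\subsection{Totally disconnected groups}\label{sec:td}

Throughout, $G$ is a totally disconnected locally compact group and $K \leq G$ is a compact open subgroup. The left Haar measure $\mu$ is normalised by $\mu(K) = 1$, and $\Delta$ is the modular function.

\textit{Quotient hypergroups}. The double cosets form the quotient hypergroup $K \bs G / K$. For $x \in G$ we put
\[
\theta(x) = \mu(K \cap xKx^{-1}) = |KxK/K|^{-1}.
\]
Then $\theta(xy) \geq \theta(x)\theta(y)$. If $G$ is unimodular, then $\theta(x^{-1}) = \theta(x)$. Let $\ell$ be a proper $K$-bi-invariant length function. We say that $K \bs G / K$ has \emph{polynomial growth} if the number of double cosets in $\{\ell \leq r\}$ is bounded by a polynomial in $r$. In Theorem~\ref{thm:rd}, $\ell$ is the length in a Cayley--Abels graph on $G/K$.

\textit{Parabolic subgroups}. For $g \in G$ let
\[
P^{\pm} = \{ x \in G \mid (g^{\mp n} x g^{\pm n})_{n \geq 0} \text{ is relatively compact} \}.
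\]
By Willis' theory \cite[Proposition 3 and Lemma 9]{Wi94}, these are closed subgroups, and $P^+$ contains a compact, relatively open subgroup $O$ with $O \subset gOg^{-1}$. Namely, $O = \bigcap_{n \geq 0} g^n V g^{-n}$ for a subgroup $V$ that is tidy for $g$. The same holds for $P^-$ and $g^{-1}$.

\textit{Hyperbolic groups}. By \cite[Theorem D]{CCMT15}, a non-amenable totally disconnected hyperbolic group with a cocompact amenable closed subgroup acts properly, cocompactly and minimally on a locally finite tree, and 2-transitively on its boundary.

\subsection{Group von Neumann algebras}

\textit{The Plancherel trace}. We write $u_x = \lambda(x)$ for the left-regular representation and $p_K = \int_K u_k \, \mathrm{d}\mu(k)$. If $G$ is unimodular, the Plancherel weight restricts to the tracial state $\tau(a) = \langle a \one_K, \one_K \rangle$ on $p_K \rL(G) p_K$. The Hecke operators $a_x = p_K u_x p_K$ satisfy $a_x \one_K = \theta(x) \one_{KxK}$, so that
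\begin{equation}\label{eq:two-norm}
\tau(a_x^* a_x) = \theta(x).
\end{equation}
For $U \subset G/K$, let $e_U$ be the projection of $\Ltwo(G)$ onto the functions supported in the preimage of $U$. We have $u_x e_U u_x^* = e_{xU}$.

\textit{Amenability}. The algebra $\rL(G)$ is amenable if it is the range of a conditional expectation on $\mathcal{B}(\Ltwo(G))$. This property passes to corners and to the von Neumann algebras of open subgroups. Nuclearity of $\Cstar(G)$ implies nuclearity of $\Cstarred(G)$, which implies amenability of $\rL(G)$.

\begin{lemma}\label{lem:nuclear}
If $K \bs G / K$ has polynomial growth, then $\Cstar(G)$ is nuclear.
\end{lemma}
\begin{proof}
Let $L \leq K$ be an open subgroup. For $n \geq 1$ let $A_n \subset p_L \Cstar(G) p_L$ be the span of the elements $p_L u_x p_L$ with $\ell(x) \leq n$. These self-adjoint subspaces contain the unit, have dense union and satisfy $A_m A_n \subset A_{m+n}$. Their dimensions grow polynomially, since a $K$-double coset contains at most $[K:L]^2$ double cosets of $L$. Kirchberg and Vaillant \cite{KV92} proved that a $\Cstar$-algebra with such a filtration of subexponential growth is nuclear. Finally, $\Cstar(G)$ is the inductive limit of the algebras $p_L \Cstar(G) p_L$.
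\end{proof}

\subsection{Contracting elements}\label{sec:contracting}

Let $G$ act by isometries on a geodesic metric space $Y$ with base point $o$, and write $|x| = d(o,xo)$. We call the action \emph{proper} if the stabiliser $K$ of $o$ is open and all sets $\{x \in G \mid |x| \leq r\}$ are compact. We then identify $G/K$ with $Go$. Every ball contains only finitely many points of $Go$.

\begin{definition}
An element $g \in G$ is \emph{contracting} if there are an integer $C \geq 1$ and a map $\pi \colon Y \to \ZZ$ with $\pi(o) = 0$ and $\pi(gy) = \pi(y) + 1$ such that the following holds for all $y,z \in Y$.
\begin{enumerate}[label=(C\arabic*),nosep]
\item $|\pi(y) - \pi(z)| \leq C d(y,z) + C$.
\item If $\pi(y) + C \leq i \leq \pi(z) - C$, then every geodesic between $y$ and $z$ contains a point at distance at most $C$ from $g^i o$.
\end{enumerate}
\end{definition}

These are standard properties of the closest point projection to a strongly contracting orbit $\langle g \rangle o$ \cite[Section 2]{ACT15}. They hold for loxodromic isometries of hyperbolic spaces and for rank one isometries of proper CAT(0)-spaces \cite{BF09}. If $g$ is contracting, then so is $g^{-1}$, with the map $-\pi$.

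We say that a geodesic \emph{passes near} a point if it comes within distance $C$ of it. If a geodesic starting at $o$ passes near $y$ and near $z$, then
\begin{equation}\label{eq:near}
d(y,z) \leq 4C + |d(o,y) - d(o,z)|.
\end{equation}
We will use the half-spaces $Y_D^+ = \{\pi \geq D\}$ and $Y_D^- = \{\pi \leq -D\}$ for $D \geq 0$. Note that, by properness, $x \in P^\pm$ if and only if the sequence $d(x g^{\pm n} o, g^{\pm n} o)$, $n \geq 0$, is bounded.

\section{Extending the Plancherel trace}

Let $U, U' \subset G/K$ be $K$-invariant sets. We say that $x \in G$ \emph{maps the complement of $U'$ into $U$} if $x(G/K \setminus U') \subset U$. An invariant mean would give $U$ and $U'$ total mass at least one. The next proposition says how much of this survives if only $\rL(G)$ is amenable.

\begin{proposition}\label{prop:mean}
Assume that $G$ is unimodular and $\rL(G)$ is amenable. There is a finitely additive probability measure $\nu$ on the $K$-invariant subsets of $G/K$ such that
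\[
\nu(U) + \nu(U') \geq \frac{\theta(x)}{\|a_x\|^2}
\]
whenever $x$ maps the complement of $U'$ into $U$.
\end{proposition}
\begin{proof}
Let $\mathrm{E} \colon \mathcal{B}(\Ltwo(G)) \to \rL(G)$ be a conditional expectation. The state $\omega = \langle \mathrm{E}(\cdot) \one_K, \one_K \rangle$ extends $\tau$. Put $\nu(U) = \omega(e_U)$ and $a = a_x$. The element $b = p_K \mathrm{E}(e_U) p_K$ is positive and $\tau(b) = \nu(U)$. Since $\mathrm{E}$ is bimodular and $\tau$ is a trace,
\[
\omega(a^* e_U a) = \tau(a^* b a) = \tau(b^{1/2} a a^* b^{1/2}) \leq \|a\|^2 \nu(U).
\]
The projections $e_U$ and $e_{U'}$ commute with $p_K$, and $(1 - e_U) u_x (1 - e_{U'}) = 0$ by assumption. So $(1 - e_U) a = (1 - e_U) a e_{U'}$, and therefore
\[
\omega(a^* (1 - e_U) a) \leq \|a\|^2 \omega(e_{U'}) = \|a\|^2 \nu(U').
\]
By \eqref{eq:two-norm}, the two left-hand sides add up to $\theta(x)$.
\end{proof}

A cocompact amenable subgroup gives a similar inequality without any loss.

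\begin{proposition}\label{prop:mean-cocompact}
Assume that $G$ contains a cocompact amenable closed subgroup $H$. There is a finite, finitely additive measure $\nu$ on the $K$-invariant subsets of $G/K$ such that $\nu(U) + \nu(U') \geq 1$ whenever some $x \in G$ maps the complement of $U'$ into $U$.
\end{proposition}
\begin{proof}
Let $m$ be an $H$-invariant mean on $G/K$. Write $G = KFH$ with $F$ finite, and put $\nu(U) = \sum_{f \in F} m(f^{-1}U)$. Then $m(y^{-1}U) \leq \nu(U)$ for every $y \in G$ and every $K$-invariant set $U$. It remains to note that $x^{-1}U \cup U' = G/K$.
\end{proof}

\section{The quotient hypergroup of a group with a contracting element}

In this section $G$ acts properly on $Y$, and $g \in G$ is contracting.

\subsection{Parabolic subgroups and turns}

\begin{lemma}\label{lem:geometry}
\begin{enumerate}[label=(\roman*),nosep]
\item Let $x \in G$ and $\varepsilon, \delta \in \{\pm 1\}$. If $d(g^{\varepsilon n} o, x g^{\delta n} o)$ is unbounded for $n \geq 0$, then $Y_D^\varepsilon \cap x Y_D^\delta = \emptyset$ for all large $D$.
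\item There is $R > 0$ with the following property. If a geodesic between $y$ and $z$ passes near $v$, and $\pi(y) + R \leq \pi(v) \leq \pi(z) - R$, then $d(v, g^j o) \leq R$ for some $j \in \ZZ$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Assume that the intersection is non-empty for all $D$. Let $n \geq |\pi(x^{-1}o)| + C$ and pick $y \in Y_{n+C}^\varepsilon \cap x Y_{n+C}^\delta$. By (C2), a geodesic from $o$ to $y$ passes near $g^{\varepsilon n} o$ and near $x g^{\delta n} o$. Since $|g^n| = |g^{-n}|$, inequality \eqref{eq:near} bounds the distance between these points by $4C + |x|$.

(ii) Let $R = C^2 + 4C + |g^{2C}|$. Choose $v'$ on the geodesic with $d(v,v') \leq C$ and put $i = \pi(v')$. By (C1) we have $|i - \pi(v)| \leq C^2 + C$. So (C2) shows that the segment from $y$ to $v'$ passes near $g^{i-C}o$, and that the segment from $v'$ to $z$ passes near $g^{i+C}o$. Hence $v'$ lies on a subsegment of length at most $2C + |g^{2C}|$ passing near $g^{i-C}o$. This gives $d(v, g^{i-C}o) \leq R$.
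\end{proof}

\begin{lemma}\label{lem:parabolic}
The groups $P^\pm$ are amenable. Each of them has an open subgroup of finite index that acts properly and cocompactly on a locally finite tree.
\end{lemma}
\begin{proof}
By symmetry we only treat $P^+$. Let $O$ be as in Section~\ref{sec:td} and let $Q = \langle O, g \rangle$, which is open in $P^+$. Elements of $\bigcup_n g^n O g^{-n}$ have bounded orbits in $Y$, while non-trivial powers of $g$ do not. So $Q = (\bigcup_n g^n O g^{-n}) \rtimes \langle g \rangle$ is an ascending HNN extension of the compact open subgroup $O$. It is amenable and acts properly and cocompactly on its Bass--Serre tree, which is locally finite.

It remains to show that $Q$ has finite index. Choose a finite set $F \subset P^+$ such that $FO$ covers the compact set $\{x \in P^+ \mid |x| \leq R\}$. Let $p \in P^+$. By (C1), the sequence $\pi(p^{-1} g^n o) - n$, $n \geq 0$, is bounded. For $n \geq C$, a geodesic from $p^{-1}o$ to $p^{-1}g^{2n}o$ passes near $p^{-1}g^n o$. So for all large $n$, Lemma~\ref{lem:geometry}(ii) provides $j$ with $|g^{-n} p g^j| \leq R$. Then $p \in g^n F Q$. Thus every finite subset of $P^+$ meets at most $|F|$ cosets of $Q$.
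\end{proof}

\begin{definition}
An element $h \in G$ is a \emph{turn} if $Y_D^- \cap h Y_D^+ = \emptyset$ for some $D$. A turn is \emph{exotic} if it does not lie in $P^- P^+$.
\end{definition}

If $Y$ is a tree and $g^\pm$ are the ends of the axis of $g$, then $h$ is a turn if and only if $hg^+ \neq g^-$. It is exotic if no element of $G$ maps the pair $(g^-,g^+)$ to $(g^-,hg^+)$.

\begin{proposition}\label{prop:no-exotic}
If there is no exotic turn, then $G = P^-$ or $P^+$ is cocompact in $G$.
\end{proposition}
\begin{proof}
Assume that there is $t \in G \setminus P^-$. By Lemma~\ref{lem:geometry}(i), we can fix $D$ with $Y_D^- \cap t Y_D^- = \emptyset$. Let $x \in G$. For every $n$, one of the points $x g^n o$ and $t^{-1} x g^n o$ lies outside $Y_D^-$. So there is $h \in \{x, t^{-1}x\}$ such that $\pi(h g^n o) > -D$ for infinitely many $n \geq 0$. By (C1), the sequence $d(g^{-n}o, h g^n o)$ is unbounded, so $h$ is a turn by Lemma~\ref{lem:geometry}(i). Write $h = pp'$ with $p \in P^-$ and $p' \in P^+$.

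We have $\pi(p g^{-n} o) \to -\infty$. So for infinitely many $n$, a geodesic from $p g^{-n} o$ to $h g^n o$ passes near $v = g^{-D-C}o$. Translating by $p^{-1}$, we obtain geodesics from $g^{-n}o$ to $p' g^n o$ that pass near $p^{-1}v$. Since $\pi(p' g^n o) \to \infty$, Lemma~\ref{lem:geometry}(ii) provides $j$ with $d(p^{-1}v, g^j o) \leq R$. Hence $pg^j$ lies in the compact set
\[
\Sigma = \{ y \in G \mid |y| \leq R + |g^{D+C}| \},
\]
and $h = (pg^j)(g^{-j}p') \in \Sigma P^+$. As $\Sigma$ does not depend on $x$, we get $G = (\Sigma \cup t\Sigma) P^+$.
\end{proof}

The next lemma will reduce Theorem~\ref{thm:contracting} to the unimodular case.

\begin{lemma}\label{lem:kernel}
If $G$ is non-amenable, then $\ker \Delta$ contains a contracting element.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:parabolic}, both $P^+$ and $P^-$ are proper subgroups. So there is $t \notin P^+ \cup P^-$. Choose $D \geq 1$ with $Y_D^+ \cap tY_D^+ = Y_D^- \cap tY_D^- = \emptyset$, and put
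\[
N = 2D + 2C, \qquad g' = g^N t g^{-N} t^{-1} \in \ker \Delta, \qquad Z = Y_D^+.
\]
If $y \in Z$, then $\pi(t^{-1}y) < D$. So $g^{-N}t^{-1}y \in Y_D^-$, and $t g^{-N} t^{-1} y \notin Y_D^-$. This shows that $g'Z \subset \{\pi > D + 2C\} \subset Z$. By (C1) and (C2), any $y \notin Z$ and $z \in g'Z$ are at distance more than $1$, and every geodesic between them passes near $g^{D+C}o$.

Subdividing geodesics into steps of length at most $1$, we see that $y \notin g'^n Z$ and $d(y,z) \leq m$ imply $z \notin g'^{n+m}Z$. Since $\emptyset \neq Z \neq Y$, the number $\pi'(y) = \max\{n \mid y \in g'^n Z\}$ is well defined, and $|\pi'(y) - \pi'(z)| \leq d(y,z) + 1$. Clearly $\pi'(g'y) = \pi'(y) + 1$. If $\pi'(y) < i < \pi'(z)$, then every geodesic between $y$ and $z$ comes within distance $C + |g^{D+C}|$ of $g'^i o$. So $\pi' - \pi'(o)$ shows that $g'$ is contracting.
\end{proof}

\subsection{A paradoxical family}\label{sec:paradox}

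For the rest of this section, we assume that $h$ is an exotic turn. Fix an integer $D \geq C$ with $Y_D^- \cap h Y_D^+ = \emptyset$, and write $Y^\pm = Y_D^\pm$. For an integer $N \geq 2D$ we consider the two \emph{letters}
\[
s_1 = g^N h g^N \qquad \text{and} \qquad s_2 = g^{2N}.
\]
A \emph{word} is a finite sequence of letters. We use the same symbol for a word and for its product in $G$.

If $y \notin Y^-$, then $g^N y \in Y^+$ and hence $h g^N y \notin Y^-$. So $\pi(s_1 y) > N - D \geq D$, and the same clearly holds for $s_2$. Since $Y^+$ and $Y^-$ are disjoint, induction gives
\begin{equation}\label{eq:ping-pong}
w(Y \setminus Y^-) \subset Y^+ \qquad \text{and equivalently} \qquad w^{-1}(Y \setminus Y^+) \subset Y^-
\end{equation}
for every non-empty word $w$. In particular, $wo \in Y^+$ and $w^{-1}o \in Y^-$.

The following lemma says that the two letters can be told apart in $K \bs G / K$, wherever they occur in a word.

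\begin{lemma}\label{lem:separation}
If $N$ is large enough, then $k c s_1 Y^+ \cap c s_2 Y^+ = \emptyset$ for every $k \in K$ and every, possibly empty, word $c$.
\end{lemma}
\begin{proof}
Put $E = D + C$ and $r = C + |g^E|$, and let $N \geq 2E$. Assume that $z$ lies in the intersection, and let $\gamma$ be a geodesic from $o$ to $z$. Put $x = c g^N h$. We have $\pi(c^{-1}o) \leq 0$. So $g^{-N}c^{-1}o \in Y^-$, which implies $\pi(x^{-1}o) < D$. On the other hand,
\[
\pi(c^{-1}z) \geq 2N + D, \qquad \pi((kc)^{-1}z) > N - D, \qquad \pi((kx)^{-1}z) \geq N + D.
\]
Since $ko = o$, it follows from (C2) that $\gamma$ passes near
\begin{enumerate}[label=(\alph*),nosep]
\item $c g^i o$ for $C \leq i \leq 2N$,
\item $k c g^i o$ for $C \leq i \leq N - E$,
\item $k x g^i o$ for $E \leq i \leq N$.
\end{enumerate}
Let $q = g^{-N} c^{-1} k c g^N$. The points $c g^i o$ and $k c g^i o$ have the same distance from $o$. So (a), (b) and \eqref{eq:near}, applied with $i = N - m$, give
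\begin{equation}\label{eq:backward}
d(q g^{-m} o, g^{-m} o) \leq 4C \qquad \text{for } E \leq m \leq N - C.
\end{equation}

Next, let $y \in G$ satisfy $\pi(y^{-1}o) \leq D$, and let $i \geq E + C$. A geodesic from $o$ to $y g^i o$ passes near $y g^E o$, so it comes within distance $r$ of $yo$. Hence
\[
0 \leq |y| + |g^i| - |y g^i| \leq 2r.
\]
We apply this to $y = x$ and to $y = c g^N$, and find that $|x g^i|$ and $|c g^{N+i}|$ differ by at most $2r + |h|$. Now (a), (c) and \eqref{eq:near} bound the distance between $k x g^i o$ and $c g^{N+i} o$. After translation by $g^{-N}c^{-1}$, this reads
\begin{equation}\label{eq:forward}
d(q h g^i o, g^i o) \leq 4C + 2r + |h| \qquad \text{for } E + C \leq i \leq N.
\end{equation}

The bounds in \eqref{eq:backward} and \eqref{eq:forward} do not depend on $N$, $c$ or $k$. Moreover \eqref{eq:backward} gives $|q| \leq 4C + 2|g^E|$. If the conclusion of the lemma fails for arbitrarily large $N$, the corresponding elements $q$ therefore have a cluster point $q_\infty$. Points of $Go$ have open stabilisers, so $q_\infty$ satisfies \eqref{eq:backward} for all $m \geq E$ and \eqref{eq:forward} for all $i \geq E + C$. This means that $q_\infty \in P^-$ and $q_\infty h \in P^+$. Thus $h \in P^- P^+$, a contradiction.
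\end{proof}

The element $h^{-1}$ is an exotic turn for $g^{-1}$, with the same constant $D$. The associated letters are $s_1^{-1}$ and $s_2^{-1}$. We fix $N$ such that Lemma~\ref{lem:separation} holds for both $(g,h)$ and $(g^{-1},h^{-1})$. For a word $w$ we define $K$-invariant subsets of $G/K = Go$ by
\[
U_w = K w Y^+ \cap Go \qquad \text{and} \qquad U'_w = K w^{-1} Y^- \cap Go.
\]

\begin{proposition}\label{prop:paradox}
Let $w$ run through the $2^n$ words of length $n \geq 1$. The sets $U_w$ are pairwise disjoint, and so are the sets $U'_w$. The element $w s_2 w$ maps the complement of $U'_w$ into $U_w$.
\end{proposition}
\begin{proof}
Let $w \neq w'$ be words of length $n$ with longest common prefix $c$. Say that $w$ continues with $s_1$ and $w'$ with $s_2$. By \eqref{eq:ping-pong} we have $wY^+ \subset c s_1 Y^+$ and $w'Y^+ \subset c s_2 Y^+$. So $U_w \cap U_{w'} = \emptyset$ by Lemma~\ref{lem:separation}. The same argument for $(g^{-1},h^{-1})$ applies to the sets $U'_w$. Finally, if $y \in Go \setminus U'_w$, then $wy \notin Y^-$. So $s_2 w y \in Y^+$ and $w s_2 w y \in U_w$.
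\end{proof}

\subsection{Norms of Hecke operators}

\begin{proposition}\label{prop:norm}
Assume that $G$ is unimodular. There is a constant $B$ such that every word $w$ of length $n \geq 1$ satisfies
\[
\|a_w\| \leq B (n+1) \theta(w)^{1/2}.
\]
\end{proposition}
\begin{proof}
Let $M$ be the number of points of $Go$ at distance at most $4C$ from $o$. We first show that for every non-empty word $v$ and every $z \in Go$,
\begin{equation}\label{eq:shadow}
\mu\{k \in K \mid kz \in vY^+\} \leq M\theta(v) \qquad \text{and} \qquad \mu\{k \in K \mid kz \in v^{-1}Y^-\} \leq M\theta(v).
\end{equation}
Fix a geodesic $\gamma$ from $o$ to $z$. If $kz \in vY^+$, then $v^{-1}k\gamma$ runs from $Y^-$ to $Y^+$, so it passes near $o$. Hence $\gamma$ passes near $k^{-1}vo$. All points $k^{-1}vo$ have the same distance from $o$. By \eqref{eq:near}, at most $M$ of them can occur. Each of them accounts for a coset of $K \cap vKv^{-1}$, which has measure $\theta(v)$. This proves the first inequality. The second one follows in the same way, using $\theta(v^{-1}) = \theta(v)$.

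If $\eta \in p_K\Ltwo(G)$ and $A \subset Go$, then $K$-invariance of $\eta$ gives
\begin{equation}\label{eq:average}
\|e_A \eta\|^2 = \int_G |\eta(x)|^2 \, \mu\{k \in K \mid kxo \in A\} \, \mathrm{d}\mu(x).
\end{equation}

Write $w = t_1 \cdots t_n$ as a product of letters. Put $v_j = t_1 \cdots t_j$ and $w_j = t_{j+1} \cdots t_n$, where $v_0$ is empty and $w_j$ is empty for $j \geq n$. For $1 \leq j \leq n$, let $A_j$ be the set of $z \in Go$ for which $j$ is the largest index with $z \in v_j Y^+$. Let $A_0$ be the set of remaining points. If $z \in A_j$ and $j \leq n-3$, then $v_{j+1}^{-1}z \notin Y^+$. By \eqref{eq:ping-pong} we get $v_{j+2}^{-1}z \in Y^-$, that is $w^{-1}z \in w_{j+2}^{-1}Y^-$.

Let $\xi, \eta \in p_K\Ltwo(G)$ be unit vectors. By \eqref{eq:shadow} and \eqref{eq:average}, for all $0 \leq j \leq n$,
\[
\|e_{A_j}\eta\|^2 \leq M\theta(v_j) \qquad \text{and} \qquad \|e_{w^{-1}A_j}\xi\|^2 \leq M\theta(w_{j+2}).
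\]
For empty words these inequalities are trivial. With $\theta_0 = \min\{\theta(s_1),\theta(s_2)\}$, we have $\theta(w) \geq \theta_0^2 \, \theta(v_j)\theta(w_{j+2})$. Therefore
\[
|\langle u_w \xi, \eta \rangle| \leq \sum_{j=0}^n \|e_{w^{-1}A_j}\xi\| \, \|e_{A_j}\eta\| \leq (n+1) M \theta_0^{-1} \theta(w)^{1/2}. \qedhere
\]
\end{proof}

\section{Relating $\rL(G)$ and cocompact amenable subgroups}

\subsection{Groups with a contracting element}

\begin{theorem}\label{thm:key}
Let $G$ act properly on a geodesic metric space with a contracting element $g$. Assume one of the following.
\begin{enumerate}[label=(\alph*),nosep]
\item $G$ is unimodular and $\rL(G)$ is amenable.
\item $G$ contains a cocompact amenable closed subgroup.
\end{enumerate}
Then there is no exotic turn. Moreover, $G$ is hyperbolic and contains a cocompact amenable closed subgroup.
\end{theorem}
\begin{proof}
Suppose that there is an exotic turn, and consider the sets from Proposition~\ref{prop:paradox}. In case (a), let $\nu$ be as in Proposition~\ref{prop:mean}. The word $w s_2 w$ has length $2n+1$, so Proposition~\ref{prop:norm} gives
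\[
\nu(U_w) + \nu(U'_w) \geq \frac{1}{B^2(2n+2)^2}
\]
for every word $w$ of length $n$. Summing over $w$, we obtain $2B^2(2n+2)^2 \geq 2^n$ for all $n$, which is absurd. In case (b), Proposition~\ref{prop:mean-cocompact} similarly gives $2\nu(G/K) \geq 2^n$ for all $n$.

So there is no exotic turn. By Proposition~\ref{prop:no-exotic} and Lemma~\ref{lem:parabolic}, $G$ has a cocompact amenable closed subgroup that acts properly and cocompactly on a locally finite tree. In particular, $G$ is compactly generated and quasi-isometric to a tree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contracting}]
The implications (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i) hold for all groups. The implication (iv) $\Rightarrow$ (v) follows from Theorem~\ref{thm:key}(b) and the result of \cite{CCMT15} recalled in Section~\ref{sec:td}.

Assume (v), and let $T$ be the tree. Since $G$ is $\sigma$-compact and transitive on the compact space $\partial T$, the stabiliser $L$ of a vertex has open orbits on $\partial T$, hence finitely many. By minimality $T$ has no leaves. So the number of $L$-orbits on the spheres around this vertex is bounded, and $L \bs G / L$ has linear growth. Lemma~\ref{lem:nuclear} gives (iii).

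Finally assume (i). By Theorem~\ref{thm:key}(a), it suffices to show that $G$ is unimodular. The open normal subgroup $G_0 = \ker \Delta$ is unimodular and non-amenable, and $\rL(G_0)$ is amenable. It contains a contracting element by Lemma~\ref{lem:kernel}. By Theorem~\ref{thm:key}(a) and \cite{CCMT15}, $G_0$ acts properly and cocompactly on a tree. Every compact subgroup of $G_0$ stabilises a vertex or an edge, and these stabilisers fall into finitely many conjugacy classes. As $G_0$ is unimodular, its compact subgroups have bounded Haar measure. For $x \in G$, the subgroups $x^n K x^{-n} \leq G_0$, $n \in \ZZ$, have measure $\Delta(x)^{-n}$. So $\Delta(x) = 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
A closed subgroup of $\Aut(T)$ without hyperbolic elements fixes a vertex, an edge or an end, and is then amenable. So $G$ contains a hyperbolic element $g$, which is contracting. If $G$ is 2-transitive on $\partial T$, then $\rL(G)$ is amenable by Theorem~\ref{thm:contracting}.

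Conversely, assume that $\rL(G)$ is amenable. By Theorems~\ref{thm:contracting} and~\ref{thm:key}(b), there is no exotic turn. The groups $P^\pm$ are the stabilisers of the ends $g^\pm$ of the axis of $g$. They are amenable, hence proper subgroups. So $P^+$ is cocompact by Proposition~\ref{prop:no-exotic}. Thus $Gg^+$ is a closed invariant subset of $\partial T$ with at least two points, and minimality gives $Gg^+ = \partial T$. If $hg^+ \neq g^-$, then $h$ is a turn, so $h \in P^-P^+$ and $hg^+ \in P^- g^+$. Hence $P^-$ is transitive on $\partial T \setminus \{g^-\}$.
\end{proof}

\subsection{Cubulated groups}

\begin{proof}[Proof of Theorem~\ref{thm:cubes}]
Let $X$ be the cube complex. We replace $X$ by its essential core and $G$ by an open subgroup of finite index. By \cite[Propositions 2.6 and 3.5]{CS11}, we may then assume that $X = X_1 \times \dots \times X_m$ with irreducible essential factors, each preserved by $G$. Fix vertices $o_i \in X_i$, and let $G_i$ be the open subgroup fixing $o_j$ for all $j \neq i$. It acts properly and cocompactly on $X_i$ and is commensurated by $G$. By rank rigidity \cite[Theorem 6.3]{CS11}, $G_i$ contains a contracting isometry of $X_i$.

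Since $\rL(G_i)$ is amenable, $G_i$ has a cocompact amenable closed subgroup. This is trivial if $G_i$ is amenable, and follows from Theorem~\ref{thm:contracting} otherwise. By Theorem~\ref{thm:key}(b), $X_i$ is hyperbolic. We now choose a point $\xi_i \in \partial X_i$.

If $G_i$ is amenable, then either $\partial X_i$ has two points, or all open finite index subgroups of $G_i$ fix the same unique point of $\partial X_i$. Since $G$ commensurates $G_i$, in both cases there is a point $\xi_i$ with finite $G$-orbit.

If $G_i$ is non-amenable, it acts properly and cocompactly on a tree $T_i$, and 2-transitively on $\partial T_i \cong \partial X_i$. Let $N_i$ be the intersection of the open finite index subgroups of $G_i$. The kernel of the action on $T_i$ is compact, so $N_i$ maps onto the corresponding intersection for the image of $G_i$ in $\Aut(T_i)$. By \cite[Proposition 3.1.2]{BM00}, $N_i$ is therefore transitive on $\partial X_i$. For $j \neq i$, the group $G_i$ fixes a vertex of the locally finite complex $X_j$, so $N_i$ acts trivially on $X_j$. In this case we choose $\xi_i$ arbitrarily.

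The $G$-orbit of $\xi = (\xi_1,\dots,\xi_m)$ is the product of a finite set with the spaces $\partial X_i$ for non-amenable $G_i$. It is compact, so the stabiliser $G_\xi$ is cocompact. This stabiliser maps properly to $\prod_i \Aut(X_i)_{\xi_i}$, which is amenable by \cite[Lemma 3.10]{CCMT15}. So $G_\xi$ is amenable.
\end{proof}

\subsection{Groups with rapid decay}

Rapid decay means that there is a polynomial $\varrho$ such that $\|\lambda(f)\| \leq \varrho(r)\|f\|_2$ for all $f$ supported in $\{\ell \leq r\}$.

\begin{proof}[Proof of Theorem~\ref{thm:rd}]
We know that (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i) from Lemma~\ref{lem:nuclear}. Let $Kx_1K, \dots, Kx_mK$ be the double cosets in $\{\ell \leq r\}$. The functions $f_i = \theta(x_i)^{1/2}\one_{Kx_iK}$ are orthonormal. The operators $b_i = \lambda(f_i) \in p_K\rL(G)p_K$ satisfy $\tau(b_i b_i^*) = 1$.

Assume (i), and put $F = \sum_i f_i \otimes f_i$. The trace $\tau$ extends to a hypertrace, so by \cite{Co76} we have
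\[
m = \sum_i \tau(b_i b_i^*) \leq \Big\| \sum_i b_i \otimes \overline{b_i} \Big\|_{\min} = \|\lambda_{G \times G}(F)\|.
\]
We apply rapid decay first in the second variable and then in the first. For $\xi, \eta \in \Ltwo(G \times G)$ this gives
\begin{align*}
|\langle F * \xi, \eta \rangle|
&\leq \varrho(r) \iint \|F(x,\cdot)\|_2 \, \|\xi(x^{-1}y,\cdot)\|_2 \, \|\eta(y,\cdot)\|_2 \, \mathrm{d}\mu(x) \, \mathrm{d}\mu(y) \\
&\leq \varrho(r)^2 \|F\|_2 \|\xi\|_2 \|\eta\|_2.
\end{align*}
Since $\|F\|_2 = m^{1/2}$, we obtain $m \leq \varrho(r)^4$. This is (iii).

Now let $H \leq G$ be a cocompact amenable closed subgroup, and let $\kappa$ be the quasi-regular representation on $\Ltwo(G/H)$. For $f \geq 0$ we have $\|\kappa(f)\| = \|\lambda(f)\|$, by amenability of $H$ and Herz' majorisation principle \cite{He70}. The $K$-fixed vectors of $\kappa$ have an orthonormal basis consisting of $d = |K \bs G / H| < \infty$ non-negative functions. In this basis, each $\kappa(f_i)$ is a non-negative matrix. The sum of the entries of a non-negative $d \times d$ matrix $A$ lies between $\|A\|$ and $d\|A\|$. As $\|b_i\| \geq 1$, it follows that
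\[
m \leq \sum_i \|\kappa(f_i)\| \leq d \, \Big\| \lambda\Big(\sum_i f_i\Big) \Big\| \leq d \varrho(r) m^{1/2}.
\]
So (iii) holds.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:key}(a) uses the conditional expectation onto $\rL(G)$ only through Proposition~\ref{prop:mean}, which holds for every unimodular totally disconnected group. The geometry enters through the paradoxical family and the norm estimate. For general CAT(0)-groups we have no substitute for either. In higher rank, the complement of a small neighbourhood of a repelling point need not be mapped close to a single attracting point.
\end{remark}

\end{document}
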